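# The general cubic fourfold is irrational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational smooth cubic fourfolds lie in finitely many Hassett divisors. We also prove that the very general member of the Hassett divisor $\mathcal C_d$ is irrational unless $d\in\{14,26,38,42,62,78,98\}$. Both results follow from a new obstruction: rationality forces a chain of rational curves in the Kähler moduli space of the K3 category of the cubic.

## 1. Introduction

Varieties are smooth, connected and projective over $\mathbb C$. For a cubic fourfold $X$, let $\rho(X)$ be the rank of the lattice of primitive Hodge classes. Let $\mathcal C_d$ be Hassett's divisor of discriminant $d$. Its members have associated K3 surfaces when $d$ is *admissible*: $d>6$ is even and not divisible by $4$, by $9$, or by an odd prime $\equiv2\pmod 3$ [Ha].

Laza [La] asks how algebraic an irrational cubic can be. His analysis rests on the conjecture that cubics without associated K3 surfaces are irrational. The best known results on rationality are these.

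* Cubics in $\mathcal C_{14},\mathcal C_{26},\mathcal C_{38},\mathcal C_{42}$ are rational (Fano, Russo–Staglianò; see [RS]).
* Cubics with $\rho=0$ are irrational (Katzarkov–Kontsevich–Pantev–Yu [KKPY]).
* The transcendental lattice of a rational cubic is, up to a twist, that of a projective K3 surface (Guéré [Gu]).
* According to the preprint [OA], the very general member of $\mathcal C_d$ is irrational for all sufficiently large admissible $d$. The threshold is ineffective, and the problem of making it explicit is recorded in [JS].

These statements exclude no explicit admissible $d$. They also allow the rational cubics to be dense, since cubics with $\rho=20$ are dense and all have associated K3 surfaces.

**Theorem A.** *There is an effectively computable $d_0$ such that every rational cubic fourfold lies in $\mathcal C_d$ for some $d\le d_0$. In particular, every cubic in a nonempty Zariski open subset of the moduli space is irrational.*

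Thus there are irrational cubics of the maximal rank $\rho=20$.

**Theorem B.** *If $X\in\mathcal C_d$ is rational and $\rho(X)=1$, then the Fricke modular curve $X_0^+(d/2)$ has genus zero, and*
$$d\in\{14,26,38,42,62,78,98\}.$$

For example, the very general cubic in $\mathcal C_{74}$ is irrational. For the very general member of a Hassett divisor, only $d=62,78,98$ remain undecided.

To state the obstruction, let $\Lambda$ be the even unimodular lattice containing $A_2\oplus H^4_{\rm prim}(X,\mathbb Z)(-1)$ with index three. This is the Mukai lattice of the Kuznetsov component [AT]. Let $T\subset\Lambda$ be the transcendental lattice and $N=T^\perp$, of signature $(2,\rho)$. Put
$$\mathcal D=\{[\Omega]\in\mathbb P(N_{\mathbb C}):\Omega^2=0,\ \Omega\cdot\bar\Omega>0\},\qquad O_T=\{g\in O(\Lambda):g|_T=1\}.$$
Let $\overline M_X$ be the Baily–Borel compactification of $M_X=O_T\backslash\mathcal D$. The two isotropic lines of $A_2\otimes\mathbb C$ define a single point $g_X\in M_X$, the *Gepner point*.

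**Theorem C.** *If $X$ is rational, then $T\subset\Lambda$ is isomorphic to the transcendental lattice inside the Mukai lattice of a projective K3 surface. Moreover, $g_X$ is joined to a cusp of $\overline M_X$ by a chain of rational curves.*

The second assertion is new. As in [KKPY, OA, Gu], we follow a summand of quantum cohomology through a weak factorization, using Iritani's blow-up theorem [I3, I4]. We show that this summand has a holomorphic period map to $M_X$. For that we prove, for all rational fourfolds, convergence of quantum cohomology on Hodge classes, integrality of the Stokes structure, and $tt^*$-positivity (§§2–4). Theorems C and B are proved in §5, and Theorem A in §6. We do not use the results of [KKPY, OA, Gu].

## 2. Positivity of TERP structures

A *TERP structure* (of weight $0$, see [HS]) is a holomorphic vector bundle $E$ on the $z$-line with:

* a connection whose only pole is at $0$, of order at most two;
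* a flat real structure $\kappa$ over $\mathbb C^*$;
* a flat, symmetric, everywhere nondegenerate pairing $E_{-z}\times E_z\to\mathbb C$ that is real on real sections.

Put $\langle a,b\rangle(z)=(\kappa a(-z),b(z))$. The *Gram matrix at radius $r$* of a holomorphic frame $e$ on $|z|\le r$ is $\langle e_i,e_j\rangle(r\zeta)$, $|\zeta|=1$. We call $E$ *positive at $r$* if some frame is orthonormal, that is, has Gram matrix $1$. Equivalently, the rescaled structure is pure and polarized.

Orthonormal frames are unique up to a constant unitary matrix. Positivity passes to sums, summands and tensor products. By Birkhoff factorization it is a $C^1$-open condition on the Gram matrix, and orthonormal frames vary continuously.

Let $\mathbb H_\pm$ be the closed half-planes bounded by a line $\ell\ni0$. We say that $E$ is *glued from $E^0$ by $S$* if there are flat real isomorphisms $\Phi_\pm:E\to E^0$ over $\mathbb H_\pm\setminus0$, bounded with bounded inverses near $0$, such that
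$$(\Phi_-a(-z),\Phi_+b(z))=(a(-z),b(z)),\qquad S=\Phi_+\Phi_-^{-1}=1+O(e^{-\varepsilon/|z|})\ \text{ in sectors around }\ell .$$
Then $S(-z)$ is adjoint to $S(z)$. Conversely, by the Malgrange–Sibuya theorem [Sa1, Ch. II], every real flat automorphism $S$ with this decay and symmetry defines such an $E$, continuously in parameters.

**Lemma 2.1.** *There is $\delta_0>0$, depending only on the rank, with the following property. Suppose $E^0$ is positive at $r$, and $\|S-1\|\le\delta_0|z|/r$ for $z\in\ell$, $|z|\le r$, in its orthonormal frame. Then $E$ is positive at $r$.*

*Proof.* The twistor bundle of $E$ on $\mathbb P^1$ is obtained from the trivial twistor bundle of $E^0$ by regluing along $\ell$ by $S$. By reality, $\|S-1\|\le\delta_0r/|z|$ for $|z|\ge r$. The Neumann series for this Riemann–Hilbert problem gives a global frame $Y$ with $Y(\infty)=1$ and $Y(0)=1+O(\delta_0)$. Its Gram matrix is constant and Hermitian, and equals $Y(\infty)^*Y(0)$. So it is positive definite. ∎

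We say $E$ has *exponential type* if it is glued from $\bigoplus_uE_u$, where the flat sections of $E_u$ are $e^{-u/z}$ times those of a regular singular TERP structure $R_u$ with quasi-unipotent monodromy. Such a structure $R$ has a frame
$$\sigma_j=z^{\alpha_j}z^{\mathcal N}\bigl(a_j+O(z^\varepsilon)\bigr),\qquad\alpha_j\in\mathbb Q.\tag{1}$$
Here $-2\pi i\mathcal N$ is the logarithm of the unipotent part of the monodromy. The $a_j$ form a basis of flat sections adapted to its weight filtration $W$, centred at $0$. The images of the leading terms in ${\rm Gr}^W$ span a TERP structure $R^{\rm gr}$.

We use two known theorems.

* **Hertling–Sevenheck** [HS, Thm. 6.6]. $R$ is positive at all small radii if and only if the filtration defined by its leading terms gives a polarized mixed Hodge structure. This condition depends only on $R^{\rm gr}$.
* **Mochizuki** [Mo], proving [HS, Conj. 9.2]. If $E$ is positive at all small radii, then so is each $R_u$.

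Call a continuous family $E(s)$ of exponential type *uniform* if the following holds locally in $s$. The distinct numbers $u$ and the automorphism $S$ vary continuously. Each $R_u(s)$ is a lattice in a fixed flat bundle with fixed real structure and pairing. It has a frame (1) that is continuous in $s$, with constant $\alpha_j$ and uniform error term.

**Proposition 2.2.** *Let $E(s)$ be a uniform family over a connected manifold or interval, with every member positive on $[1/2,1]$. If one member is positive on $(0,1]$, then all are.*

*Proof.* We show that positivity on $(0,1]$ is closed and open in $s$.

*Closedness.* This is the radial case of Simpson's main estimate. Suppose $E$ is positive on $(0,1]$, and use coordinates $r$ and $\zeta=z/r$. Differentiating orthonormality shows that, after a unitary change of frame depending on $r$, the matrices of $\nabla_{\zeta\partial_\zeta}$ and $\nabla_{r\partial_r}$ are
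$$\frac{\mathcal U}{r\zeta}+\mathcal Q-\frac{\zeta\,\mathcal U^*}{r},\qquad\frac{\mathcal U}{r\zeta}+\frac{\zeta\,\mathcal U^*}{r},\qquad\mathcal Q=\mathcal Q^*.$$
Write $'=r\partial_r$. Flatness gives $\mathcal U'=[\mathcal Q,\mathcal U]$ and $\mathcal Q'=2r^{-2}[\mathcal U,\mathcal U^*]$. So the eigenvalues $u_i$ of $\mathcal U$ are constant. The function $g=|\mathcal U|^2-\sum|u_i|^2$ satisfies Henrici's inequality $0\le g\le C|[\mathcal U,\mathcal U^*]|$, and
$$g''=4r^{-2}|[\mathcal U,\mathcal U^*]|^2+4|[\mathcal Q,\mathcal U]|^2\ge4C^{-2}g^2 .$$
Comparison with solutions that blow up at both ends of an interval gives $g\le C'/(\log r)^2$, with $C'$ depending only on the rank.

Now let $s_k\to s$, with each $E(s_k)$ positive on $(0,1]$. At $r=3/4$ the orthonormal frames converge. On $[r_0,3/4]$ the matrices $\mathcal U$, and hence $\mathcal Q$, are uniformly bounded. At fixed $z$ the frames solve $e'=e(2\zeta\mathcal U^*/r-\mathcal Q)$. A subsequence therefore converges to orthonormal frames of $E(s)$.

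*Openness.* Suppose $E(s_0)$ is positive on $(0,1]$. By the two quoted theorems, each $R_u^{\rm gr}(s_0)$ is positive at small radii. Put $y=-\log r$ and $\mathsf n=i\mathcal N$, a real infinitesimal isometry. Then
$$r^{-\alpha_j}\sigma_j(r\zeta)=e^{iy\mathsf n}\bigl(e_j+O(e^{-\varepsilon y})\bigr),\qquad e_j=\zeta^{\alpha_j}\zeta^{\mathcal N}a_j .$$
Let $w_j$ be the weight of $a_j$. In
$$\langle e^{iy\mathsf n}e_j,e^{iy\mathsf n}e_k\rangle=\sum_m\frac{(2iy)^m}{m!}\langle e_j,\mathsf n^me_k\rangle$$
the terms with $2m>w_j+w_k$ vanish. Hence the Gram matrix of $r^{-\alpha_j}y^{-w_j/2}\sigma_j$ converges, locally uniformly in $s$, to the corresponding Gram matrix of $R_u^{\rm gr}(s)$. The latter is independent of $r<1$.

It follows that $R_u(s)$ is positive on a fixed interval $(0,r_0]$ for $s$ near $s_0$. Its orthonormal frames differ from $\sigma$ by matrices that, with their inverses, are $O(r^{-M})$. Multiplying by $e^{\bar uz/r^2}$ gives orthonormal frames of $E_u$.

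The $(u,v)$ block of $S-1$ vanishes unless ${\rm Re}((u-v)/z)>0$. So the exponential factors only decrease its norm, and $\|S-1\|\le C|z|^{-M'}e^{-\varepsilon/|z|}$ in these frames. By Lemma 2.1, $E(s)$ is positive on a fixed interval $(0,r_1]$. On the compact interval $[r_1,1]$ positivity is an open condition. ∎

## 3. Good varieties

Let $Y$ have dimension $n$. Let $A=\bigoplus A^p\subset H^{\rm ev}(Y,\mathbb C)$ be the span of the rational Hodge classes. Choose ample integral classes $\omega_i$ forming a basis of $A^1$. We consider the quantum product at
$$\tau=\sum\omega_i\log x_i+t,\qquad t\in A.$$
Call $Y$ *convergent* if this power series in $(x,t)$ converges near $0$. By the dimension axiom, the contribution of a curve class $\beta$ is a polynomial in $t^{(\ge2)}$ of degree $O(\deg\beta)$. So convergence is independent of the $\omega_i$, and it holds for $t$ in any bounded set once $x$ is small.

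The quantum connection on the trivial bundle $E(\tau)$ with fibre $H^{\rm ev}(Y)$ is
$$\nabla_a=\partial_a+z^{-1}a\star,\qquad\nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu .$$
Here $U$ is quantum multiplication by the Euler field, and $\mu=p-n/2$ on $H^{2p}$.

Let $L=e^{-\tau/z}+\cdots$ be the standard fundamental solution. Put $K(Y)=K^0_{\rm top}(Y)/{\rm torsion}$ and ${\rm Ch}=(2\pi i)^{\deg/2}{\rm ch}$. The Gamma structure [I1, GGI] consists of the flat sections
$$f_V=(2\pi)^{-n/2}Lz^{-\mu}z^{c_1}\widehat\Gamma_Y{\rm Ch}V,\qquad V\in K(Y).$$
They satisfy $(f_V(e^{-\pi i}z),f_{V'}(z))=\chi(V,V')$, and $\chi$ is unimodular. Declaring them real makes $E(\tau)$ a TERP structure. It has a direct summand $E^A(\tau)$ with fibre $A$.

By homogeneity, $E(\tau)$ at radius $r$ is isomorphic, compatibly with the $f_V$, to $E(\tau^r)$ at radius $1$, where
$$\tau^r=-c_1\log r+\sum_p r^{p-1}\tau^{(p)}.\tag{2}$$

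For $a\in A^p$ put $C_0(a,b)=(-1)^p(-z)^{n-2p}\int\bar ab$. Extend this by $C_0(fa,gb)=\overline{f(-z)}g(z)C_0(a,b)$. From the definitions, the Gram matrix of $E^A(\tau)$ at radius $1$ is
$$C_0(L^{-1}a,\gamma L^{-1}b),\qquad\gamma=\exp\Bigl(-2\sum_{k\text{ odd}}z^{-k}(\log\widehat\Gamma_Y)_k\Bigr).\tag{3}$$

For an ample real class $\eta$, set $G_\eta(a,b)=C_0(a,e^{-2\eta/z}b)$. This Gram matrix is positive. Indeed, on a Lefschetz string $a,\eta a,\dots,\eta^ma$, the Hankel minors $\det(1/(m-i-j)!)_{0\le i,j\le k}$ have sign $(-1)^{k(k+1)/2}$. Together with the Hodge–Riemann relations, this shows that Gram–Schmidt in order of increasing degree yields an orthonormal frame.

**Lemma 3.1** (cf. [I2]). *Let $Y$ be convergent. Let $\eta$, $t$ and $r$ range over compact subsets of the ample cone, of $A$ and of $(0,\infty)$. For large $y$, $E^A(-y\eta+t)$ is positive at $r$.*

*Proof.* By (2) we may take $r=1$. We may also take $t^{(0)}=0$, since this only contributes a scalar exponential. Then $L^{-1}=e^{\tau/z}(1+O(e^{-\varepsilon y}))$. Rescale $A^p$ by $y^{p-n/2}$. Multiplication by a bounded class of positive degree then tends to $0$, so (3) tends to $G_\eta$. ∎

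Consider the open set of $\tau$ in the domain of convergence for which $E^A(\tau)$ is positive on $[1/2,1]$. Let $B_Y$ be its component containing the points of Lemma 3.1 with $y\gg0$. Let $B_Y^\circ\subset B_Y$ be the locus where $U$ has the maximal number of distinct eigenvalues. It is connected.

For an eigenvalue $u$ and a generic closed half-plane $\mathbb H$, with a branch of $\log z$, put
$$K_u=\{V\in K(Y):e^{u/z}f_V\text{ has polynomial growth as }z\to0\text{ in }\mathbb H\}.$$
Call a convergent $Y$ *integral* if, on a nonempty open subset of $B_Y^\circ$:

* the formal summands of the connection are exponential twists of regular singular connections with quasi-unipotent monodromy;
* $K(Y)=\bigoplus_uK_u$.

These properties then hold on all of $B_Y^\circ$. Indeed, regularity of a summand $R$ is the analytic condition $(z\nabla_z)^jR\subset z^{-{\rm rk}R}R$ for all $j$. The formal monodromy and Stokes data are then locally constant [Sa1, Ch. II]. As $(\tau,\mathbb H)$ moves, the decomposition changes by mutations with respect to $\chi$. Since $\chi$ is unimodular and block triangular, these mutations are integral.

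Thus $K_u$ is a flat lattice in $R_u$, and $E(\tau)$ is a TERP structure of exponential type. Locally the $R_u(\tau)$ are holomorphic families of lattices in a fixed flat bundle. Outside a proper analytic subset, the filtration by leading terms has constant ranks on each ${\rm Gr}^W_k$. So the family $E^A$ is uniform on a connected dense open set $B_Y^{\circ\circ}\subset B_Y^\circ$.

**Definition.** $Y$ is *good* if it is convergent and integral, and $E^A(\tau)$ is positive on $(0,1]$ for some $\tau\in B_Y^{\circ\circ}$. By Proposition 2.2, this then holds for every $\tau\in B_Y^{\circ\circ}$.

**Lemma 3.2.** *The following are good: projective spaces; varieties of dimension at most $2$ with nef canonical class; and $\mathbb P^1\times C$ for a curve $C$ of positive genus.*

*Proof.* For $\mathbb P^m$, convergence is in [I5], and integrality is Gamma conjecture II [GGI]. For every $\tau\in A^1$, $E(\tau)$ is the TERP structure of the mirror Laurent polynomial [I1]. It is therefore positive at every radius, by Sabbah's theorem [Sa2, Thm. 4.10].

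In the second case there are no quantum corrections, and $L=e^{-\tau/z}$. There is a single, regular singular summand, and the family is uniform. By (2) and (3), the Gram matrix at $\tau=-\eta$ and radius $r$ is $G_{\eta+(\gamma_E-\log r)K_Y}$, where $\gamma_E$ is Euler's constant. This class is ample for $r\le1$.

For $\mathbb P^1\times C$, let $h,e$ be the point classes of the two factors. Only fibres of degree one contribute to the potential. So $L$ is obtained from the solution for $\mathbb P^1$ by substituting $t_h+t_{he}e$ for $t_h$ and multiplying by $\exp(-t_ee/z)$. Since $e^2=0$, the section $f_{V\boxtimes V'}$ has the exponential growth of $f_V$. Each $R_u$ is the structure of $C$ at a parameter holomorphic in $\tau$. For $t_{he}=0$, $E(\tau)$ is a tensor product of positive structures. ∎

## 4. Blow-ups

Let $\varphi:\tilde Y\to Y$ be the blow-up of $i:Z\hookrightarrow Y$, of codimension $c\in\{2,3,4\}$. Let $j:D\hookrightarrow\tilde Y$ be the exceptional divisor, with projection $\pi:D\to Z$, and put $h=-[D]$. Let $\nu_1,\dots,\nu_c$ be the Chern roots of the normal bundle, and $\nu=\sum\nu_i$. With $\omega_i$ ample on $Y$, write
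$$\tilde\tau=\sum\varphi^*\omega_i\log x_i+h\log q+t,\qquad s=(x,t).$$
Let $k$ run through $\{0\}$, $\{-1,0\}$ or $\{-1,0,1\}$ for $c=2,3,4$ respectively. Put
$$\lambda_k=(e^{-\pi i(2k+1)}q)^{1/(c-1)},\qquad q_k=\pm i(c-1)^{-1/2}\lambda_k^{-c/2}.$$

**Iritani's theorem** ([I3, Thm. 5.18], [I4]). *There is a formal invertible change of variables $t\mapsto(\tau,(\varsigma_k)_k)$ on Hodge classes, and a homogeneous isomorphism*
$$\Psi=(\Psi_Y,(\Psi_k)_k):E_{\tilde Y}(\tilde\tau)\to E^0:=E_Y(\tau)\oplus\bigoplus_kE_Z(\varsigma_k),$$
*formal in $s$ and $z$, preserving connections and pairings. The parameters $\tau,\varsigma_k$ are $\sum\omega_i\log x_i$ plus power series in $s$, with constant terms $O(q^{-1})$ and $(c-1)\lambda_k-\nu\log\lambda_k+O(\lambda_k^{-1})$ respectively. At $s=0$, for $0\le l\le c-2$,*
$$\Psi_Y=\varphi_*+O(q^{-1}),\qquad\Psi_k\varphi^*=O(q_k),\qquad\Psi_kj_*(h^l\pi^*b)=-q_k\lambda_k^{l+1}\bigl(b+O(\lambda_k^{-1})\bigr).$$

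Our $\lambda_k$ is Iritani's $-\lambda_k$. Changing $k$ by $c-1$ only shifts $\varsigma_k$ by $2\pi i\nu$. By homogeneity we may set $q=1$. We do so unless stated otherwise, and write $\tilde E(s)$ and $E^0(s)$ for the two sides.

**Theorem 4.1.** *Suppose $Z$ is good. Then $Y$ is good if and only if $\tilde Y$ is good. In that case the change of variables converges. For small $s$ with all $x_i\neq0$, $\tilde E(s)$ is glued from $E^0(s)$, and $\Phi_+^{-1}$ induces, up to signs, Orlov's isomorphism*
$$K(Y)\oplus\bigoplus_kK(Z)\to K(\tilde Y),\qquad(V,(V_k))\mapsto\varphi^*V+\sum_kj_*(\pi^*V_k\otimes\mathcal O(k)).\tag{4}$$

Compatibility with (4) was conjectured by Iritani. Shen–Shoemaker [SS] proved a version along the exceptional curve direction.

Assume that $Z$ and one of $Y,\tilde Y$ are good. Fix a generic closed half-plane $\mathbb H_+$ inside the sector $-5\pi/6<\arg z<\pi/3$. At $s=0$ the summands of $E^0$ are exponential twists of regular singular connections, with distinct exponents $0$ and $(c-1)\lambda_k$.

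By the Hukuhara–Turrittin theorem, $\Psi|_{s=0}$ has unique sectorial lifts $\Phi_\pm$ on $\mathbb H_\pm$. By uniqueness, they intertwine the residues $\omega_i$, and each is the inverse adjoint of the other. Put $\omega=\sum\omega_i$.

### Step 1: convergence

We make the formal reconstruction of [I3, §5.8] analytic. Call the convergent side $E_1$, with coordinates $w$ centred at $s=0$, and the other side $E_2$. In this step, orient $\Psi$ and $\Phi_\pm$ from $E_2$ to $E_1$.

Let $L_m(w,z)\prod x_i^{-\omega_i/z}$ be the fundamental solution of $E_m$ in the parameter directions, normalized by $L_m(0,z)=1$. The coefficients of $L_m$ are polynomials in $z^{-1}$, and $L_m=1+O(z^{-1})$. Formally,
$$L_1\Psi(0)=\Psi(w)L_2.\tag{5}$$

The part of $L_1$ of degree $m$ in $w$ is found recursively by inverting $mz+{\rm ad}\,\omega$. This inverse has norm at most $C\max(1,|mz|^{-M})$. Hence that part has norm at most
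$$(C|w|)^m\prod_{l\le m}\max(1,|lz|^{-M}).$$
For every $\varepsilon'>0$ we obtain $\|L_1^{\pm1}\|\le Ce^{\varepsilon'/|z|}$ when $w$ is small. The bound for the inverse follows from the pairing.

Interpolate between $\Phi_+$ and $\Phi_-$ by an angular cutoff near $\ell$. This gives a smooth matrix $\Phi(z)$ with Taylor series $\Psi(0)$ and $\bar\partial\Phi=O(e^{-\varepsilon/|z|})$. For small $w$, the form $\alpha=L_1(\bar\partial\Phi)\Phi^{-1}L_1^{-1}$ is smooth, flat at $z=0$ and holomorphic in $w$.

On a small disc, the Neumann series of the Cauchy transform solves $\bar\partial H=\alpha H$ with $H$ invertible and holomorphic in $w$. Normalize by $H|_{w=0}=\Phi$. Then $H^{-1}L_1\Phi$ is holomorphic on the punctured disc and equals $1$ at $w=0$. Let $g_+g_-$ be its Birkhoff factorization, with $g_-=1+O(z^{-1})$.

Compare $L_1\Phi=(Hg_+)g_-$ with (5), order by order in $w$. Uniqueness of the formal factorization gives $g_-=L_2$. So $L_2$ converges in $w$. The $z^{-1}$-coefficient of $L_2\cdot1$ gives the coordinates of $E_2$. Hence the change of variables converges, and so does the quantum product of $E_2$.

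For $\tilde Y$, convergence at $q=1$ is equivalent to convergence as defined in §3. Indeed, consider a nonzero term with curve class $\beta$ and degree $m$ in $t^{(\ge2)}$. The dimension axiom determines $h\cdot\beta$ from $\varphi_*\beta$ and the insertions. It also shows that $1+\deg\beta$ is comparable to $1+\deg\varphi_*\beta+m$.

Finally,
$$\Phi_\pm(s):=L_1\Phi_\pm L_2^{-1}=L_1(\Phi_\pm\Phi^{-1})L_1^{-1}\cdot Hg_+$$
is flat and bounded, with bounded inverse. The resulting automorphism of $E^0$ satisfies
$$S(s)=S(0)+O(|s|e^{-\varepsilon/|z|}),\tag{6}$$
and $S(s)-1$ is strictly block triangular on each ray of $\ell$.

### Step 2: integrality

By flatness, it suffices to check (4) at $s=0$, after removing the factor $\prod x_i^{-\omega_i/z}$. By homogeneity, we may replace the limit $z\to0$ at $q=1$ by the limit $q\to\infty$ at $z=1$, with $\arg q=(1-c)\arg z$.

For degree reasons, only lines in the fibres of $\pi$ contribute at $s=0$. With $\vartheta=-q\partial_q$, flat sections satisfy
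$$\vartheta f=hf+q\,j_*\pi^*\pi_*j^*f.$$
The section $f_V$ is determined by its leading term $(2\pi)^{-n/2}q^{-h}\widehat\Gamma_{\tilde Y}{\rm Ch}V$ as $q\to0$. We use
$$j^*\widehat\Gamma_{\tilde Y}=\widehat\Gamma_Z\,\Gamma(1-h)\prod\Gamma(1+h+\nu_i),\qquad\pi_*g(h)={\rm Res}_0\frac{g(p)}{\prod(p+\nu_i)},$$
where ${\rm Res}_0$ sums the residues at nilpotent values of $p$.

*Exceptional classes.* For the class $j_*(\pi^*V\otimes\mathcal O(k))$ we have $f=j_*g$, where $\vartheta g=hg-q\pi^*\pi_*(hg)$. The function $F=\pi_*g$ satisfies
$$\pi_*(h^lg)=\vartheta^lF\quad(l<c),\qquad\prod(\vartheta+\nu_i)F=-q\vartheta F.$$
The initial term is computed from Riemann–Roch and the identity $\Gamma(1-h)(e^{2\pi ih}-1)/h=2\pi i\,e^{\pi ih}/\Gamma(1+h)$. It gives
$$F=2\pi i\,(2\pi)^{-n/2}\,\widehat\Gamma_Z{\rm Ch}V\sum{\rm Res}_p\ \lambda_k^{-(c-1)p}\frac{\prod\Gamma(p+\nu_i)}{\Gamma(1+p)} .$$
The sum is the Meijer function $G^{c,0}_{1,c}(\lambda_k^{c-1})$. By [Lu, §5.7] it equals
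$$(2\pi)^{(c-2)/2}(c-1)^{-1/2}e^{-(c-1)\lambda_k}\lambda_k^{\nu-c/2}\bigl(1+O(\lambda_k^{-1})\bigr).$$
This holds for $|\arg\lambda_k^{c-1}|<3\pi/2$ if $c=2$, and for $|\arg\lambda_k^{c-1}|<c\pi$ if $c>2$. For our values of $k$, these ranges contain $\mathbb H_+$.

The coefficient of $h^l$ in $g$ is asymptotic to $\lambda_k^{c-1-l}F$. Therefore
$$\Psi_kf\sim-(c-1)q_k\lambda_k^cF\sim\pm(2\pi)^{-(n-c)/2}e^{-(c-1)\lambda_k}\lambda_k^{\nu}\,\widehat\Gamma_Z{\rm Ch}V .$$
This is the leading term of $\pm f_V$ in $E_Z(\varsigma_k)$.

*Pulled-back classes.* For the class $\varphi^*V$, put $F=\pi_*j^*f$. Then
$$\pi_*(h^lj^*f)=\vartheta^lF\quad(l\le c-2),\qquad\prod(\vartheta+\nu_i)F=-\vartheta(qF),\qquad q\partial_q\varphi_*f=i_*F.$$
The solution with the required initial term is $F=q\partial_qJ$, where
$$J=(2\pi)^{-n/2}\,\widehat\Gamma_Z{\rm Ch}(i^*V)\frac1{2\pi i}\int_{{\rm Re}\,p=1/2}q^{-p}\,\Gamma(-p)\prod\Gamma(p+\nu_i)\,dp .$$
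Thus $\varphi_*f=v+i_*J$ for a constant $v$. The blow-up formula for multiplicative characteristic classes [Fu, §15.4] gives
$$\varphi_*(q^{-h}\widehat\Gamma_{\tilde Y})=\widehat\Gamma_Y+i_*\Bigl(\widehat\Gamma_Z\,{\rm Res}_0\ q^{-p}\Gamma(-p)\prod\Gamma(p+\nu_i)\Bigr).$$
Letting $q\to0$, we find $v=(2\pi)^{-n/2}\widehat\Gamma_Y{\rm Ch}V$.

All $\vartheta^lJ$ are $O(|q|^{-1/2})$ on closed subsectors of $|\arg q|<(c+1)\pi/2$. This range contains $\mathbb H_+$. So $f$ is bounded there, and $\Psi_Yf\to v$.

In both cases the growth rate holds on a closed half-plane, on which each of the other exponentials dominates somewhere. Hence $\Phi_+f$ has no component in the other summands. The remaining component is determined by its leading term. This proves (4).

By adjunction, $\Phi_-$ is integral too. So $\tilde E(s)$ is glued from $E^0(s)$, and the pairs $(R_u,K_u)$ of $\tilde Y$ are those of $Y$ and of the copies of $Z$.

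From now on take $s=e^{-y}\xi$, with $\xi$ near $(1,\dots,1;0)$ and $y$ large. Then $\tau(s)\in B_Y$ and $\varsigma_k(s)\in B_Z$. For small $\delta>0$ and $r=e^{\delta y}$,
$$\tilde\tau^{\,r}=-y\bigl(\varphi^*\omega+\delta c_1(\tilde Y)\bigr)+O(1)\in B_{\tilde Y},\tag{7}$$
because the class in brackets is ample. These parameters fill open sets. Hence both $Y$ and $\tilde Y$ are integral.

### Step 3: positivity

We now restrict all structures to their $A$-summands.

**(a)** *There is $\delta>0$ such that, for every $r_1>0$, $\tilde E(s)$ is positive on $[r_1,e^{\delta y}]$ when $y$ is large.*

Write the fundamental solution at $s=0$ as $\mathcal L(q,z)q^{-h/z}$, with $\mathcal L=1+O(q)$. By (2) and (3), the Gram matrix at radius $r$ is
$$C_0\Bigl(\mathcal L^{-1}a,\ \gamma\,e^{-2(y\varphi^*\omega'+c_1(\tilde Y)\log r)/z}\mathcal L^{-1}b\Bigr)+O(e^{-y/2}),\tag{8}$$
where $q=r^{1-c}$ and $\omega'=\omega+O(1/y)$. Assign weights
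$$(w,w')=(n-2p,\,0)\ \text{ on }\varphi^*A^p(Y),\qquad(w,w')=(n-c-2p,\ c-2-2l)\ \text{ on }j_*(h^l\pi^*A^p(Z)).$$
The first weight defines the weight filtration of $\varphi^*\omega$. Cup products and $\mathcal L$ preserve this filtration. Its associated graded is the orthogonal sum
$$A(Y)\oplus\bigl(A(Z)\otimes H^*(\mathbb P^{c-2})\bigr),$$
and $C_0$ induces the forms $C_0$ of $Y$ and of $Z\times\mathbb P^{c-2}$.

On the first summand $h\star$ induces zero. On the second it induces quantum multiplication for $\mathbb P^{c-2}$, with $h^{c-1}=-q$. The Gamma class induces $1$ on the first summand and $\Gamma(1+h)^c\Gamma(1-h)$ on the second. The latter gives the same $\gamma$ as $\Gamma(1+h)^{c-1}=\widehat\Gamma_{\mathbb P^{c-2}}$.

Suppose $r$ stays in a compact set, and rescale the basis by $y^{-w/2}$. Then (8) tends to $G^Y_\omega\oplus(G^Z_\omega\otimes G)$, where $G$ is a Gram matrix of the small quantum cohomology of $\mathbb P^{c-2}$. This limit is positive, by the proof of Lemma 3.2.

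Suppose instead that $m=\log r\to\infty$ and $m/y\to0$. Rescale by $y^{-w/2}m^{-w'/2}$. A component of degree $d$ that lowers $w$ by $e$ is multiplied by $m^{-d}(m/y)^{e/2}$. So $\gamma$ and $\mathcal L$ tend to $1$, and (8) tends to the positive matrix
$$G^Y_\omega\oplus G^{Z\times\mathbb P^{c-2}}_{\omega+(c-1)h}.$$
Since this holds along every such sequence, there are $r_2$ and $\delta$ such that positivity holds on $[r_2,e^{\delta y}]$ for large $y$. The first limit handles $[r_1,r_2]$. This proves (a).

**(b)** *There is $r_1>0$ such that, for large $y$ and generic $\xi$, $\tilde E(s)$ is positive on $(0,r_1]$ if and only if $E^0(s)$ is.*

For $0\le\theta\le1$, let $E^\theta$ be glued from $E^0(s)$ by $1+\theta(S-1)$. This map is real, flat and unipotent, and has the required symmetry. Thus $E^1=\tilde E(s)$. For generic $\xi$ the family $E^\theta$ is uniform, since its formal summands are constant.

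The proof of Lemma 3.1 describes the orthonormal frames of $E^0(s)$ at a fixed radius $r$ as $y\to\infty$. One rescales a homogeneous basis by powers of $r$, by $y^{-w/2}$ and by $e^{\bar uz/r^2}$, where $u$ is the degree zero part of the parameter of the summand. One then applies a matrix whose limit is independent of $r$.

The map $S(0)$ commutes with $\omega$, so it preserves the weight filtration. Rescaling by $y^{-w/2}$ therefore does not increase its entries. The exponential factors do not increase the nonzero blocks of $S-1$ either. With (6), we get
$$\|S-1\|\le Cr^{-n}e^{-\varepsilon/|z|}\qquad(|z|\le r,\ \ r_1/2\le r\le r_1,\ \ y\ge y(r_1)),$$
with $C,\varepsilon$ independent of $r_1$. For small $r_1$, Lemma 2.1 shows that every $E^\theta$ is positive on $[r_1/2,r_1]$. Proposition 2.2, applied to the parameter $\theta$, proves (b).

By Lemma 3.1, $E^0(s)$ is positive on $[r_1,1]$ for large $y$. So $E^0(s)$ is positive on $(0,1]$ if and only if $\tilde E(s)$ is positive on $(0,e^{\delta y}]$. In view of (7), this proves Theorem 4.1. ∎

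**Corollary 4.2.** *All varieties of dimension at most two, and all rational fourfolds, are good.*

*Proof.* Every surface is connected to one in Lemma 3.2 by blow-ups and blow-downs of points. For fourfolds, apply weak factorization [AKMW], starting from $\mathbb P^4$. ∎

## 5. The period of the K3 atom

### Atoms

Let $Y$ be a surface or a rational fourfold. Then $A^\perp\subset H^{\rm ev}(Y)$ lies in the middle degree, so $\mu$ vanishes on it. Flatness gives $\partial_aU=a\star$ on $A^\perp$, and this operator commutes with $U$.

The derivative of a spectral projector of $U|_{A^\perp}$ is therefore a multiple of $\partial_aU\oint(\lambda-U)^{-2}d\lambda=0$. So the generalized eigenspaces in $A^\perp$ are constant, and their eigenvalues $u$ are *single-valued* on $B_Y^\circ$. We call these eigenvalues the *atoms* of $Y$. A closely related constancy is used in [OA, Gu].

If ${\rm ch}V\in A^\perp$, then $f_V$ is a constant multiple of $e^{-U/z}{\rm ch}V$. Hence the transcendental part $T_u$ of $K_u$ is a fixed sublattice of $K(Y)$. The monodromy of the local system $K_u$ acts trivially on it.

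By Theorem 4.1, the atoms of a blow-up are those of $Y$, together with those of $Z$ if $Z$ is a surface. This correspondence preserves $R_u$, the lattice $(K_u,\chi)$ and its Hodge structure.

### The atom of a rational cubic

Let $X$ be a rational cubic with hyperplane class $H$, and put $\tau_0=-yH$ with $y$ large. By Givental's computation [Gi], $U(\tau_0)$ has three simple nonzero eigenvalues and the eigenvalue $0$ with multiplicity $24$. It vanishes on $H^4_{\rm prim}$.

The pairings of flat sections with the unit are $z^{-2}\phi(e^{-y}z^{-3})$, where
$$\bigl(\partial^5-3Q(3\partial+1)(3\partial+2)\bigr)\phi(Q)=0,\qquad\partial=Q\partial_Q .$$
The two formal solutions at $Q=\infty$ without exponential factor have exponents $-1/3$ and $-2/3$. So the formal summand $R_0(\tau_0)$ is regular singular with trivial monodromy. In a flat basis of it, the component of the unit has a simple pole.

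Gromov–Witten invariants are invariant under the monodromy group of cubics, which is Zariski dense in $O(H^4_{\rm prim})$ [Be]. For generic $\tau$, it follows that $U$ is scalar on the orthogonal complement of the primitive part of $\tau$ in $H^4_{\rm prim}$. Thus $X$ has a single atom $u$. It satisfies $u(\tau_0)=0$ and ${\rm rk}\,K_u\ge21$.

Take $\tau$ near $\tau_0$ and $V\in K_u(\tau)$. Parallel transport from $\tau$ to $\tau_0$ has norm at most $e^{C|\tau-\tau_0|/|z|}$. So $f_V(\tau_0)=O(e^{\varepsilon/|z|})$ on $\mathbb H$, with $\varepsilon$ small, and $f_V(\tau_0)$ lies in the summand $R_0$. That summand has trivial monodromy, so $\chi$ is symmetric on $K_u$.

Follow $u$ along a weak factorization from $X$ to $\mathbb P^4$. Since $\mathbb P^4$ has no atoms, $u$ becomes an atom of a surface centre. That surface has $p_g>0$. Continue to its minimal model $\Sigma$, which has nef canonical class. Then $K_u\cong K(\Sigma)$.

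Symmetry of $\chi$ makes $K_\Sigma$ numerically trivial. Since $p_g(\Sigma)=1$ and ${\rm rk}\,K(\Sigma)\ge21$, the surface $\Sigma$ is a K3 surface. In particular ${\rm rk}\,K_u=24$, so $\tau_0\in B_X^\circ$.

At $\tau_0$, the lattice $K_u$ contains all classes with Chern character in $H^4_{\rm prim}$. These form a primitive copy of $H^4_{\rm prim}(X,\mathbb Z)$ [AT, Prop. 2.3]. Its complement in $(K_u,-\chi)$ is even and positive definite, of rank $2$ and discriminant $3$, so it is $A_2$. Thus $(K_u,-\chi)=\Lambda$ and $T_u=T$. This proves the first assertion of Theorem C.

### The period map

Each atom $(Y,u)$ in the chain from $X$ to $\Sigma$ comes with an identification $T_u=T$. Locally on $B_Y^\circ$ it extends to an isometry $(K_u,-\chi)\cong\Lambda$, unique up to $O_T$.

On $\Sigma$, the structure $R_u$ has trivial monodromy. Its sections have at most simple poles in a flat basis. Their polar parts span the isotropic line of
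$$\Omega=\exp(\tau^{(1)}/2\pi i)\in N_{\mathbb C}.\tag{9}$$
By Theorem 4.1 and analytic continuation, the same description holds at general points for every $(Y,u)$ in the chain. The polar parts span an isotropic line $\mathbb C\Omega\subset N_{\mathbb C}$.

Now use positivity. On $B_Y^{\circ\circ}$, the theorems of Mochizuki and Hertling–Sevenheck show that the pole order filtration is a polarized Hodge structure on $N$. So $\Omega\cdot\bar\Omega$ never vanishes. By connectedness and induction from $\Sigma$, it is positive.

The components of $\mathcal D$ are bounded symmetric domains. By Riemann's extension theorem and the maximum principle, we obtain a locally liftable holomorphic map
$$P_Y:B_Y^\circ\to M_X .$$
It does not depend on $\tau^{(0)}$, and it is invariant under (2). It is also invariant under $\tau\mapsto\tau+2\pi i\omega_i$, since tensoring by a line bundle fixes $T_u$.

### Proof of Theorem C

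An *arc* for $Y$ is a path $\tau(\epsilon)=\eta\log\epsilon+t(\epsilon)$ in $B_Y^\circ$, for small $\epsilon>0$. Here $\eta$ is a rational ample class, and $t$ is analytic at $0$ in a root of $\epsilon$.

We claim that $P_Y$ has a limit in $\overline M_X$ along every arc, and that all these limits are joined by chains of rational curves.

Fix a basis $\omega_i$ of ample classes. Consider a small polydisc with coordinates $x$ and $t^{(p)}$, $p\ne1$. By Lemma 3.1, $P_Y$ is defined on the complement of a proper analytic subset. Blow up smooth centres to make this subset a normal crossings divisor. By Borel's extension theorem [Bo], applied on finite covers if necessary, $P_Y$ then extends holomorphically to $\overline M_X$.

The fibre over the origin is rationally chain connected, because the modification is a composition of smooth blow-ups. Take an arc with $\eta$ in the interior of the cone spanned by the $\omega_i$. Set $t^{(0)}=0$ and apply (2) with $r=\epsilon^\delta$, for small rational $\delta>0$. This leaves $P_Y$ unchanged and makes the arc tend to the origin. Its lift tends to a point of the fibre. The claim follows for one cone. Such open cones cover the connected ample cone, so it follows in general.

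Thus $(Y,u)$ defines a class in $\overline M_X$ modulo chains of rational curves. This class is preserved at each step of the chain. Indeed, in Theorem 4.1 take $s=\epsilon\xi$ with $\xi$ generic. Then $\tau(s)$ and $\varsigma_k(s)$ are arcs for $Y$ and $Z$. By (7), $\tilde\tau^{\,r}$ with $r=\epsilon^{-\delta}$ is an arc for $\tilde Y$. Corresponding atoms have equal periods along these arcs.

For $\Sigma$, the period (9) tends to a cusp. For $X$, use the arc $H\log\epsilon$. There the flat sections attached to primitive classes are constant, so they pair holomorphically with every section. The polar part of the unit is nonzero and hence spans a line orthogonal to $H^4_{\rm prim}$. So $P_X=g_X$ along this arc. ∎

### Proof of Theorem B

If $\rho(X)=1$, then $\Sigma$ has Picard rank one and degree $d$. So $d$ is admissible [Ha], and $N$ is the sum of a hyperbolic plane and $\langle d\rangle$. The group $O_T$ is the subgroup of $O(N)$ acting trivially on $N^*/N$. Therefore $\overline M_X=X_0^+(d/2)$ [Do, Thm. 7.1]. By Theorem C, this curve has genus zero.

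The curve $X_0^+(m)$, $m>1$, has genus zero exactly for
$$m=2,\dots,21,\ 23,\dots,27,\ 29,\ 31,\ 32,\ 35,\ 36,\ 39,\ 41,\ 47,\ 49,\ 50,\ 59,\ 71$$
(see [Og]). Among these, $2m$ is admissible only for $m=7,13,19,21,31,39,49$. ∎

## 6. Rational curves through the Gepner point

In this section, "bounded" and the constants $c,C>0$ are absolute and effective, except in the convergence argument of Lemma 6.2.

**Proposition 6.1.** *If a rational curve in $\overline M_X$ passes through $g_X$, then $N$ has a nondegenerate sublattice of rank at least $3$ and bounded discriminant that contains $A_2$.*

This implies Theorem A. If $X$ is rational, such a curve exists by Theorem C. The complement of $A_2$ in the sublattice is a nonzero definite lattice of primitive Hodge classes, of bounded discriminant. By Minkowski's theorem it contains a nonzero class $v$ of bounded square. Then $X\in\mathcal C_d$ for some $d\le3|v^2|$.

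To prove the proposition, take an irreducible component of the preimage of the curve in $\mathcal D$ that passes through an isotropic line of $A_2\otimes\mathbb C$. Let $\tilde C$ be its normalization and $G\subset O_T$ its stabilizer. Then $G\backslash\tilde C$ is $\mathbb P^1$ minus a finite set.

Let $N'\subset N$ be the smallest primitive sublattice whose complexification contains all periods $\Omega$ of $\tilde C$. It contains $A_2$ and has signature $(2,n-2)$, with $3\le n\le22$. Put $\Delta=|{\rm disc}\,N'|$.

Let $G_1\subset G$ consist of the elements congruent to $1$ modulo $3$. It is neat and has bounded index. It acts trivially on $T$ and on the definite complement of $N'$ in $N$. As $\Lambda$ is unimodular, it acts trivially on $N'^*/N'$.

The curve $C_1=G_1\backslash\tilde C$ carries a nonconstant variation of Hodge structure with fibre $N'$. Its monodromy at each puncture is unipotent and nontrivial. Let $\varpi$ be the curvature form of the Hodge line bundle. Let $e$ be the number of points of $\mathbb P^1$ that are punctures or branch points of $C_1\to\mathbb P^1$. The Schwarz lemma and Riemann–Hurwitz give
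$$0<\int_{C_1}\varpi\le C|\chi(C_1)|\le Ce.\tag{10}$$
We show that each of these $e$ points accounts for a large area when $\Delta$ is large.

For $v\in N'_{\mathbb R}$, put $R_v=2|v\cdot\Omega|^2/(\Omega\cdot\bar\Omega)$. The Hodge norm is $\|v\|^2=2R_v-v^2$. Kudla's Green function [Ku] is
$$\xi_v=e^{\pi v^2}\int_1^\infty e^{-2\pi R_vt}\,\frac{dt}t\ \ge0 .$$
Let $\mathsf e$ be a unit vector of type $(1,1)$ in the direction of the derivative of the period. Direct differentiation gives
$$\frac i{2\pi}\partial\bar\partial\xi_v=\phi_v-e^{\pi v^2}[{\rm div}(v\cdot\Omega)],\qquad\phi_v=\bigl(4\pi|v\cdot\mathsf e|^2-1\bigr)e^{-\pi\|v\|^2}\varpi .\tag{11}$$
This is the Kudla–Millson form. As a function of $v$, it is a Hermite function of degree two. So its Fourier transform is $-\phi_v$.

**Lemma 6.2.** *Let $L\subset N'_{\mathbb R}$ be a $G_1$-invariant lattice, proportional to a rational lattice, with $|{\rm disc}\,L|=1$. Put*
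$$\mathcal G_L=\sum_{v\in L\setminus0}\xi_v+\sum_{v\in L^*\setminus0}\xi_v .$$
*On the compactification of $C_1$ we have $\frac i{2\pi}\partial\bar\partial\mathcal G_L=2\varpi-\mathfrak m_L$. Here $\mathfrak m_L$ is a positive measure of mass $2\int\varpi$. On $C_1$ it is the sum of the divisors $e^{\pi v^2}[{\rm div}(v\cdot\Omega)]$.*

*Proof.* We first check convergence in $L^1_{\rm loc}$. Let $V_0\subset N'_{\mathbb R}$ be the subspace orthogonal to all periods. By Deligne's semisimplicity theorem [De], the isotypic components of the monodromy are subvariations, and the unitary ones have flat Hodge filtration. Since the period is nonconstant, the sum of the unitary components is exactly $V_0$. So $V_0$ is defined over $\overline{\mathbb Q}$.

By minimality of $N'$, $V_0$ contains no nonzero rational vector. Liouville's inequality then gives $\sup|v\cdot\Omega|\ge c\|v\|^{-M}$ on any fixed disc, for nonzero $v$ in $L$ or $L^*$. Since
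$$\xi_v\le e^{-\pi\|v\|^2}\log\bigl(1+1/(2\pi R_v)\bigr),$$
the series converges in $L^1_{\rm loc}$.

Poisson summation gives $\sum_L\phi_v+\sum_{L^*}\phi_v=0$. Since $\phi_0=-\varpi$, summing (11) proves the equation on $C_1$.

Near a puncture, choose a subharmonic potential $\psi$ for the finite measure $2\varpi$. Then $\mathcal G_L-\psi$ is superharmonic and bounded below, so it extends superharmonically across the puncture. Thus $\mathfrak m_L$ extends as a positive measure. Integrating the equation gives its mass. ∎

*Punctures.* Take $L=\Delta^{-1/2n}N'$. Let $\mathcal N$ be the logarithm of the monodromy at a puncture with local coordinate $t$, and put $y=-\log|t|$. The monodromy is trivial on $N'^*/N'$, and $\mathcal N^3=0$. So $2\mathcal N$ is a nonzero element of $\bigwedge^2N'$. By the Schwarz lemma, its Hodge norm is at most $C/y$.

By Mahler's theorem on exterior powers, the first two successive minima of $L$ have product at most $C\Delta^{-1/n}/y$. Hence $L$ has at least $c\Delta^{1/n}y$ vectors with $\|v\|\le1$. Each nonzero one has $\xi_v\ge c$. So $\mathcal G_L\ge c\Delta^{1/n}y-C$, and $\mathfrak m_L$ has an atom of mass at least $c\Delta^{1/n}$ at the puncture.

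*Branch points.* Suppose $g\in G$ fixes $p\in\tilde C$ and acts nontrivially on $\tilde C$. It has finite, hence bounded, order. Let $F$ be the minimal polynomial of its eigenvalue on $\Omega(p)$. Put $N_1=\ker F(g)\subset N'$, and let $N_2$ be its orthogonal complement in $N'$. Then $N_2\perp\Omega(p)$.

Suppose $N_2=0$. Since $g$ acts nontrivially on $N'$, we have $F(1)\ne0$. So $N'$ lies in the coinvariant lattice $(\Lambda^g)^\perp\subset N$. This lattice has bounded discriminant, because $\Lambda$ is unimodular and $g$ has bounded order. In this case the proposition is proved.

Suppose $N_2\ne0$. The lattice
$$L_0=N'+F(g)N'^*$$
lies between $N'$ and $N'^*$, so it is $G_1$-invariant. It depends only on $F$ and on $g$ modulo $G_1$. Thus boundedly many such lattices occur.

Up to bounded indices, $N'$ is $N_1\oplus N_2$ and $L_0$ is $N_1\oplus N_2^*$. Write $\Delta_i=|{\rm disc}\,N_i|$ and $k={\rm rk}\,N_2<n$. Rescale $L_0$ to a lattice $L$ with $|{\rm disc}\,L|=1$. Minkowski's theorem, applied to $N_2^*$, gives a nonzero $v\in L$ orthogonal to $\Omega(p)$ with
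$$\|v\|\le C\Delta_2^{-1/2k}(\Delta_2/\Delta_1)^{1/2n}\le C\Delta^{-1/2n^2}.$$
The multiples of $v$ give $\mathfrak m_L$ an atom at $p$ of mass at least
$$\sum_{m\ne0}e^{-\pi m^2\|v\|^2}\ge\|v\|^{-1}-1\ge c\Delta^{1/2n^2}-1 .$$

*Conclusion.* Unless the proposition has already been proved, each of the $e$ special points lies below an atom of mass at least $c\Delta^{1/2n^2}-1$. These atoms belong to boundedly many measures $\mathfrak m_L$. Lemma 6.2 and (10) give
$$e\,\bigl(c\Delta^{1/2n^2}-1\bigr)\le Ce,\qquad e>0 .$$
So $\Delta$ is bounded. This proves Proposition 6.1 and Theorem A. ∎
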